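\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title[A.p. elliptic systems and flat bands]{Almost periodic elliptic systems and absence of flat bands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathscr M}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
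\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We consider elliptic systems of arbitrary order with constant principal part and arbitrary smooth or Gevrey quasi-periodic lower order terms, under a matching arithmetic condition on the frequencies. In dimensions two and three we prove that the density of states is log-H\"older continuous whenever the determinant of the principal symbol has no repeated factor. In the periodic self-adjoint case the spectrum is therefore purely absolutely continuous. Both statements fail for repeated factors, and in dimension four. In every dimension we extend Thomas' theorem to operators $Q(D)+V$ with positive nonsingular principal symbol and Gevrey periodic potential. The results are applied to anisotropic Maxwell and elasticity operators.
\end{abstract}

\maketitle

\section{Introduction}

Elliptic operators with almost periodic (a.p.) coefficients on $\R^d$ have a spectral theory in which the density of states replaces the eigenvalue counting function. Its foundations are due to Coburn, Moyer and Singer \cite{CMS} and to Shubin \cite{Shubin}. Oliaro, Rodino and Wahlberg \cite{ORW} built a Gevrey calculus for a.p. operators and deduced regularity of solutions for hypoelliptic equations of constant strength. A basic question about such equations, which a regularity theory leaves open, is whether the density of states can have an atom. For periodic self-adjoint elliptic operators an atom is the same as an $L^2$ eigenvalue, or \emph{flat band}, and it is the only obstruction to absolute continuity of the spectrum \cite{Kuchment1,Kuchment2}.

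The classical answers concern operators related to the Laplacian. Thomas \cite{Thomas} excluded flat bands for $-\Delta+V$. Magnetic potentials were added by Birman and Suslina \cite{BS} for $d=2$ and by Sobolev \cite{Sobolev} for all $d$, and Morame \cite{Morame} treated the isotropic Maxwell operator. Many refinements are surveyed in \cite[Section 6]{Kuchment2}. Without periodicity, Craig and Simon \cite{CS} proved log-H\"older continuity of the density of states of $-\Delta+V$ for $d=1$, and Bourgain and Klein \cite{BK} for $d=2,3$. For higher order operators and for systems, on the other hand, flat bands do occur \cite{Kuchment1}. They occur even with constant principal part and trigonometric polynomial coefficients, in the models of twisted bilayer graphene \cite{TKV,GZ}.

The purpose of this paper is to show that, for constant principal part and in the physical dimensions, flat bands always require a repeated characteristic factor. Consider an $N\times N$ elliptic system
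\begin{equation}\label{intro1}
L=A(D)+\sum_{|\alpha|<m}B_\alpha(x)D^\alpha ,
\end{equation}
where $A$ is homogeneous of degree $m\geq1$. We call $L$ \emph{reduced} if the polynomial $\det A$ has no repeated factor over $\C$. Our main result, Theorem \ref{main}, says that if $d=2$ or $3$, $L$ is reduced and self-adjoint, and the $B_\alpha$ are quasi-periodic, then the density of states measure $\nu$ satisfies
\begin{equation}\label{intro2}
\nu([E-\ep,E+\ep])\leq C_\kappa\,(\log 1/\ep)^{-\kappa}\quad\mbox{for every }\kappa<1,
\end{equation}
locally uniformly in $E$. The coefficients may be smooth with Diophantine frequencies, or Gevrey with frequencies subject to the weaker condition \eqref{arith}. No smallness or structure is required of them, and the theorem has a version without self-adjointness. In particular:

\smallskip
\emph{In dimensions two and three, a reduced elliptic system \eqref{intro1} with smooth periodic coefficients has no $L^2$ eigenvalues. If it is self-adjoint, its spectrum is purely absolutely continuous.}
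\smallskip

This is false without the word ``reduced'', and it is false for $d=4$. For scalar operators in the plane, being reduced is necessary as well as sufficient for the absence of flat bands for all lower order terms. As applications we obtain absolute continuity for periodic scalar modulations of every birefringent medium and of generic anisotropic elastic media.

Our second result has no restriction on the dimension. Let $Q$ be a polynomial whose principal part $Q_m$ is positive on $\R^d\setminus0$ and has no critical point in $\C^d\setminus0$; the latter condition is generic. Theorem \ref{alldim} says that $Q(D)+V$ has no $L^2$ eigenvalues if $V$ is periodic and belongs to some Gevrey class.

Thomas' argument rests on a complex quasimomentum $k$ for which $(k+n)^2$ is large at every point $n$ of the dual lattice. It exists because the imaginary part of $(k+n)^2$ is affine in $n$, a property that a general symbol lacks. We keep the complex quasimomentum but do without this lower bound. For \eqref{intro2} we reduce $L$ microlocally, to all orders, to a scalar operator with constant coefficients. This develops the gauge transformations of Sobolev \cite{Sobolev} and of Kuchment and Levendorski\u{\i} \cite{KL}; see also \cite{LMPPS}. The return to real quasimomenta uses subharmonicity, as in \cite{CS}, but in the variable $k$ instead of the energy. For the second result we prove a separation lemma for lattice points near complex level sets of a polynomial. The scheme of separated clusters, Schur complements and Cartan-type estimates in which it is used is Bourgain's \cite{Bourgain}.

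The paper is arranged as follows. Section \ref{secprel} fixes the setting. Section \ref{secchar} contains the counterexamples and the geometric lemma in which the restriction $d\leq3$ enters. The normal form is constructed in Section \ref{seccalc} and the main theorem is proved in Section \ref{secdos}. Section \ref{secgevrey}, on Gevrey potentials, is independent of Sections \ref{secchar}--\ref{secdos}. Section \ref{secappl} gives the applications.

\section{Preliminaries on almost periodic operators}\label{secprel}

We write $D=-i\partial$ and $\T^l=(\R/2\pi\Z)^l$. The letters $c,C$ denote positive constants that may change from line to line. Fix $\omega_1,\dots,\omega_l\in\R^d$, $l\geq1$, and put
$$
\omega x=(\omega_1\cdot x,\dots,\omega_l\cdot x),\qquad n\omega=n_1\omega_1+\dots+n_l\omega_l,\qquad x\in\R^d,\ n\in\Z^l .
$$
For $1\leq s<\infty$ the Gevrey class $G^s(\T^l)$ is defined by the estimates
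\begin{equation}\label{gevrey}
|\partial^\alpha F(\theta)|\leq C^{1+|\alpha|}(\alpha!)^s .
\end{equation}
They are equivalent to bounds $|F_n|\leq C\exp(-c|n|^{1/s})$ on the Fourier coefficients. The class is closed under products, derivatives and $F\mapsto e^F$, with control of the constants. The function $F(\omega x)$ then belongs to the space $G^s_{\rm ap}(\R^d)$ of \cite{ORW}. We set $G^\infty=C^\infty$. We always assume that, for $n\in\Z^l\setminus0$,
\begin{equation}\label{arith}
\begin{aligned}
|n\omega|&\geq c_\ep\exp(-\ep|n|^{1/s})\quad\mbox{for every }\ep>0,&&\mbox{if }s<\infty,\\
|n\omega|&\geq c|n|^{-C},&&\mbox{if }s=\infty .
\end{aligned}
\end{equation}
This is the condition familiar from global Gevrey hypoellipticity on the torus \cite{GPY}. The periodic case is $l=d$ with $\omega_1,\dots,\omega_d$ a basis, and then \eqref{arith} holds with $s=\infty$.

\begin{defn}\label{defop}
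A \emph{quasi-periodic elliptic system} is a family
$$
L_\theta=A(D)+\sum_{|\alpha|<m}B_\alpha(\theta+\omega x)D^\alpha,\qquad\theta\in\T^l,
$$
where $A$ is an $N\times N$ matrix of homogeneous polynomials of degree $m\geq1$, $P=\det A$ has no zero in $\R^d\setminus0$, and the matrices $B_\alpha$ have entries in $G^s(\T^l)$. It is \emph{reduced} if $P$ has no repeated irreducible factor over $\C$.
\end{defn}

We regard $L=(L_\theta)$ as a closed operator in $\mathscr H=L^2(\T^l;L^2(\R^d;\C^N))$, with domain $\mathscr D=L^2(\T^l;H^m(\R^d;\C^N))$. For $k\in\C^d$ we denote by $L(k)$ the operator obtained on replacing $D$ by $D+k$.

Let $\M$ be the von Neumann algebra of bounded measurable families $T=(T_\theta)$ of operators on $L^2(\R^d;\C^N)$ such that $T_{\theta+\omega x}=U_xT_\theta U_x^{-1}$, where $U_xu=u(\cdot+x)$. It has the faithful normal semifinite trace
$$
\Tr T=\int_{\T^l}\operatorname{tr}\big(1_{[0,1]^d}T_\theta1_{[0,1]^d}\big)\,d\theta ,
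$$
where $d\theta$ has mass one (cf. \cite{CMS,Shubin}). For a measurable set $Z\subseteq\R^d$ we have $\Tr1_Z(D)=N(2\pi)^{-d}|Z|$. We define
$$
n_L(\ep)=\Tr1_{[0,\ep]}(|L|),\qquad |L|=(L^*L)^{1/2}.
$$
If $L$ is self-adjoint, its density of states measure is $\nu(I)=\Tr1_I(L)$, so that $\nu([E-\ep,E+\ep])=n_{L-E}(\ep)$. For real $k$, conjugation by $e^{ik\cdot x}$ is an automorphism of $\M$ that preserves the trace. Hence
\begin{equation}\label{gauge}
n_{L(k)}(\ep)=n_L(\ep),\qquad k\in\R^d .
\end{equation}

The next two lemmas are standard, the second being due to Brown \cite{Brown}. We recall their short proofs.

\begin{lem}\label{compare}
Let $e,f_1,\dots,f_r\in\M$ be projections and $T_1,\dots,T_r\in\M$. If the map $u\mapsto(f_iT_iu)_{i=1}^r$ is injective on $\ran e$, then $\Tr e\leq\sum\Tr f_i$.
\end{lem}
\begin{proof}
Let $g_i$ project on $(\ker f_iT_i)^\perp$ and let $g=\bigvee g_i$. Then $g$ is injective on $\ran e$. The polar decompositions of $ge$ and $f_iT_i$ give $\Tr e\leq\Tr g$ and $\Tr g_i\leq\Tr f_i$, and we have $\Tr g\leq\sum\Tr g_i$.
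\end{proof}

\begin{lem}\label{brown}
Let $\Pi\in\M$ be a projection of finite trace and let $M(z)$ be holomorphic with values in $\Pi\M\Pi$. Then $\Tr\log|M(z)|$, computed in $\Pi\M\Pi$, is subharmonic, the constant $-\infty$ being allowed.
\end{lem}
\begin{proof}
For $\eta>0$ we have
$$
\partial_z\partial_{\bar z}\Tr\log(M^*M+\eta)=\eta\Tr\big((M^*M+\eta)^{-1}(M')^*(MM^*+\eta)^{-1}M'\big)\geq0 .
$$
Now take the decreasing limit as $\eta\to0$.
\end{proof}

Finally we quote from Floquet theory that a self-adjoint elliptic system with smooth periodic coefficients, in $L^2$ with a smooth positive periodic weight, has no singular continuous spectrum \cite{Kuchment1,FS}. Its spectrum is thus purely absolutely continuous if it has no eigenvalues.

\section{Complex characteristics}\label{secchar}

We first show that the hypotheses of the main theorem cannot be dropped. Flat bands of $\partial_{\bar z}^2+V$ were found in \cite{GZ}. The following elementary version uses the idea of \cite{TKV} of cancelling the poles of a meromorphic function against zeros of a solution.

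\begin{example}\label{ex1}
Let $d=2$, $z=x_1+ix_2$ and $z_1=(1+i)/2$. Choose a smooth $\Z^2$-periodic function $g$ that vanishes only at $0$ and $z_1$ modulo $\Z^2$, with $g=z$ near $0$ and $g=\bar z-\bar z_1$ near $z_1$. This is possible because the two winding numbers add up to zero. Then $V=-\partial_{\bar z}^2g/g$ is smooth and periodic. The function
$$
w=\frac{g}{z(z-1)}
$$
is smooth, all its derivatives are $O(|z|^{-2})$, and $Rw=0$ for $R=\partial_{\bar z}^2+V$. Thus $R$ and the self-adjoint operator $R^*R$ have the eigenvalue $0$.

More generally, let $P$ be a homogeneous elliptic polynomial in two variables with a repeated factor. After a real linear change of variables, $P(D)=P_1(D)\partial_{\bar z}^2$. Then $P_1(D)R$ has principal symbol $P$ and annihilates $w$.
\end{example}

\begin{example}\label{ex2}
On $\R^4=\R^2\times\R^2$ the self-adjoint operator $R^*R\otimes I+I\otimes R^*R$ annihilates $w\otimes w$. Its principal symbol is
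$$
\tfrac1{16}\big(|\xi'|^2+i|\xi''|^2\big)\big(|\xi'|^2-i|\xi''|^2\big),
$$
which is elliptic and has no repeated factor.
\end{example}

From now until the end of Section \ref{secdos} we assume that $d\in\{2,3\}$ and that $L$ is reduced. The next lemma provides an imaginary direction in which no frequency is resonant.

\begin{lem}\label{direction}
Put $v_n=n\omega/|n\omega|$. There exist $y\in\R^d$ with $|y|\leq1$, and $c,\sigma>0$, such that
\begin{equation}\label{nonres}
|P(\xi+iy)|+|v_n\cdot\nabla P(\xi+iy)|\geq c|n|^{-\sigma},\qquad\xi\in\R^d,\quad n\in\Z^l\setminus0 .
\end{equation}
\end{lem}
\begin{proof}
By ellipticity, $|P(\xi+iy)|\geq1$ for $|y|\leq1$ and large $\xi$. So we need only consider $\zeta=\xi+iy$ in a fixed bounded set. Let $v$ be a real unit vector and $\partial_v=v\cdot\nabla$.

If $d=2$, then $P$ is a product of pairwise non-proportional linear forms, none of which vanishes at $v$. Hence $P$ and $\partial_vP$ have no common zero in $\C^2\setminus0$. By compactness any $y$ with $0<|y|\leq1$ will do.

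Let $d=3$. Then $\mu=\deg P\geq2$, since no linear form is elliptic. Let $R_v(\zeta)$ be the resultant of $t\mapsto P(\zeta+tv)$ and its derivative. In terms of the roots $t_i$ it equals $\pm P(v)^{2\mu-1}\prod_{i\neq j}(t_i-t_j)$. It is a polynomial in $(v,\zeta)$, homogeneous of degree $\mu(\mu-1)$ in $\zeta$, and invariant under translation of $\zeta$ along $\C v$. Expanding Sylvester's determinant along its last column gives, for bounded $\zeta$,
\begin{equation}\label{resultant}
|R_v(\zeta)|\leq C\big(|P(\zeta)|+|\partial_vP(\zeta)|\big).
\end{equation}
Moreover $R_v\not\equiv0$. Otherwise $P$ and $\partial_vP$ would have a common irreducible factor $P_1$. As this factor is not repeated in $P$, it would divide $\partial_vP_1$. Then $\partial_vP_1=0$ and $P_1(v)=P_1(0)=0$, against ellipticity. By compactness, $\max_{|\zeta|=1}|R_v(\zeta)|\geq c$ uniformly in $v$.

We use the following observation twice. A form $F$ of degree $k$ on a complex plane, whose maximum modulus on the unit sphere is at least $c$, factors as $\gamma\prod_j\langle\cdot,b_j\rangle$ with $|b_j|=1$ and $|\gamma|\geq c$. Therefore the set $\{|F|\leq t\}$ lies within distance $(t/c)^{1/k}$ of $k$ complex lines through the origin.

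Suppose $|P(\zeta)|+|\partial_vP(\zeta)|\leq t<1$. Apply the observation to $R_v$ on the orthogonal complement of $\C v$. By \eqref{resultant}, $\zeta$ lies within $\delta=Ct^{1/(\mu(\mu-1))}$ of one of $\mu(\mu-1)$ complex planes that contain $\C v$ and depend only on $v$. At the projection of $\zeta$ on this plane we have $|P|\leq C\delta$. Since $|P(v)|\geq c$, the observation applies to the restriction of $P$ to the plane. So $\zeta$ lies within $Ct^{1/K}$ of one of $K=\mu^2(\mu-1)$ complex lines that depend only on $v$.

The imaginary parts of the points of a complex line form a real subspace of dimension at most two. Hence the set of $y$ in the unit ball of $\R^3$ for which such a $\zeta=\xi+iy$ exists has measure at most $Ct^{1/K}$, uniformly in $v$. Take $v=v_n$ and $t=c|n|^{-K(l+1)}$, and sum over $n$. For small $c$ the sum is less than the measure of the unit ball.
\end{proof}

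We fix such a $y$ and set
$$
p(\xi)=P(\xi+iy),\qquad\Sigma=\{\xi\in\R^d:\ p(\xi)=0\}.
$$
The set $\Sigma$ is compact, and $\nabla p\neq0$ on $\Sigma$ by \eqref{nonres}.

\section{Pseudodifferential calculus}\label{seccalc}

For $h>0$ and a symbol $b(\theta,\xi)$, let $\Op(b)$ be the family $b(\theta+\omega x,hD)$ in the Kohn--Nirenberg quantization. The operator $L_h=h^mL(iy/h)$ equals $\Op(a)$, where
$$
a=A(\xi+iy)+\sum_{|\alpha|<m}h^{m-|\alpha|}B_\alpha(\theta)(\xi+iy)^\alpha .
$$
We shall also replace $L$ by $L-E$, with $E$ in a compact subset of $\C$. The parameter $E$ is then carried along like an additional $\xi$ variable in which we never differentiate. All bounds below are uniform in it, and we omit it from the notation.

\begin{defn}
For $U\subseteq\R^d$ open, $\mathscr G(U)$ is the space of $f\in C^\infty(\T^l\times U)$ with the following property. For each $\beta$ and each compact $K\subseteq U$, the functions $\partial_\xi^\beta f(\cdot,\xi)$, $\xi\in K$, satisfy \eqref{gevrey} with a common constant, which may depend on $\beta$ and $K$. For $s=\infty$ no condition is imposed. A \emph{formal sum} is a formal series $\sum_{j\geq0}h^jb_j$ whose coefficients are matrices over $\mathscr G(U)$. The \emph{symbol product} is
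$$
b\circ b'=\sum_\alpha\frac{h^{|\alpha|}}{\alpha!}\,\partial_\xi^\alpha b\;D_x^\alpha b',\qquad\mbox{where } D_xe^{in\cdot\theta}=(n\omega)e^{in\cdot\theta}.
$$
\end{defn}

The product is associative. A square formal sum is invertible if its leading coefficient has an inverse with entries in $\mathscr G(U)$. Scalar formal sums that do not depend on $\theta$ commute with each other. The space $\mathscr G(U)$ is closed under $f\mapsto e^f$.

\begin{lem}\label{transport}
Let $f\in\mathscr G(U)$ and let $f_0(\xi)$ be its mean over $\T^l$. There exist $\psi,g\in\mathscr G(U)$ such that
$$
f+\nabla p\cdot D_x\psi=f_0+pg .
$$
\end{lem}
\begin{proof}
For $n\neq0$ put $\delta_n=n\omega\cdot\nabla p$ and $\Delta_n=|\delta_n|^2+|p|^2$. Define the Fourier coefficients by $\psi_0=g_0=0$ and
$$
\psi_n=-f_n\overline{\delta_n}/\Delta_n,\qquad g_n=f_n\overline p/\Delta_n .
$$
Then $f_n+\delta_n\psi_n=pg_n$. By \eqref{nonres} we have $\Delta_n\geq c|n|^{-2\sigma}\min(1,|n\omega|^2)$. On compact sets each derivative of $\Delta_n$ is $O(|n|^2)$. By \eqref{arith}, each fixed derivative of $\overline{\delta_n}/\Delta_n$ and of $\overline p/\Delta_n$ is therefore $O(\exp(\ep|n|^{1/s}))$ for every $\ep>0$ if $s<\infty$, and polynomially bounded in $n$ if $s=\infty$. The decay of the $f_n$ and of their derivatives now gives $\psi,g\in\mathscr G(U)$.
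\end{proof}

\begin{prop}\label{normalform}
Every $\xi_0\in\Sigma$ has a neighborhood on which there exist $N\times N$ formal sums $X,F,G$ and a scalar formal sum $\lambda=p+\sum_{j\geq1}h^jp_j(\xi)$, independent of $\theta$, such that
$$
X\circ a=\lambda\circ G,\qquad F\circ G=I .
$$
\end{prop}
\begin{proof}
Since $\nabla p(\xi_0)\neq0$, the matrix $A(\xi_0+iy)$ has rank $N-1$. After permuting rows and columns we may assume that the lower right block $A_{22}$ of size $N-1$ is invertible near $\xi_0$. The corresponding block $a_{22}$ of $a$ is then an invertible formal sum. Gaussian elimination, that is, multiplication on both sides by invertible formal sums, transforms $a$ into
$$
\diag\big(a_{11}-a_{12}\circ a_{22}^{-1}\circ a_{21},\,I\big).
$$
The leading coefficient of the first entry is $\pm p/\det A_{22}$. One more multiplication gives $\diag(q,I)$ with $q=p+O(h)$ scalar. For $N=1$ we simply take $q=a$.

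Let $j\geq1$ and suppose that the coefficients of $q$ of order less than $j$ do not depend on $\theta$. Apply Lemma \ref{transport} to the coefficient $q_j$ of $h^j$. Let $\Phi=\exp(h^{j-1}\psi)$, expanded in powers of $h$, and let $\Phi_0$ be its leading coefficient. Since $q$ and $\Phi$ are scalar and $D_xq=O(h)$,
$$
q\circ\Phi-\Phi\circ q=h^j\Phi_0\,\nabla p\cdot D_x\psi+O(h^{j+1}).
$$
Consequently, with the inverse taken for the symbol product,
$$
(1-h^jg)\circ\Phi^{-1}\circ q\circ\Phi=q+h^j(\nabla p\cdot D_x\psi-pg)+O(h^{j+1}).
$$
The coefficient of $h^j$ is now the mean of $q_j$, and the lower ones are unchanged.

The factors used at step $j\geq2$ are $1+O(h^{j-1})$, so their products converge as formal sums. We obtain invertible $X'$ and $F$ with $X'\circ a\circ F=\diag(\lambda,I)$. It remains to set $G=F^{-1}$ and $X=\diag(1,\lambda I)\circ X'$.
\end{proof}

We next pass to operators. The result says that $L_h$ has a polynomial lower bound outside a subspace of very small trace.

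\begin{prop}\label{apriori}
For each integer $J\geq2$ there exist $r,C,h_0$ with the following property. For $0<h\leq h_0$ there are $T_1,\dots,T_r\in\M$ and projections $f_1,\dots,f_r\in\M$ such that $\Tr f_i\leq Ch^{J-1-d}$ and
\begin{equation}\label{aprioriest}
\|u\|\leq Ch^{1-J}\|L_hu\|+C\sum_{i=1}^r\|f_iT_iu\|,\qquad u\in\mathscr D .
\end{equation}
\end{prop}
\begin{proof}
Write $[b]$ for the sum of the terms of order less than $J$ of a formal sum $b$. We use the standard semiclassical calculus \cite[Chapter 4]{Zworski} in the following form. If the coefficients of $b$ have compact support in $\xi$, then $\Op([b])\in\M$ is bounded uniformly in $h$. If $b'$ is of the same kind, or $b'=a$, then
$$
\Op([b])\Op([b'])=\Op([b\circ b'])+O(h^J)
$$
in operator norm. For $b'=a$ this also holds with $L_h$ in place of $\Op([a])$.

Cover $\Sigma$ by finitely many balls $U_i$ such that Proposition \ref{normalform} holds near $\overline{U_i}$. Since $\nabla p\neq0$ on $\Sigma$, we may assume that $\re(\gamma_i\partial_{j_i}p)\geq c$ on $U_i$, for some index $j_i$ and some $|\gamma_i|=1$. Choose $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i=1$ near $\Sigma$, and let $\chi_0=1-\sum\chi_i$. Applying the Fourier multiplier with symbol $\chi_0(\xi)A(\xi+iy)^{-1}$, of order $-m$, to $L_hu$ gives
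\begin{equation}\label{ellipticpart}
\|\chi_0(hD)u\|\leq C\|L_hu\|+Ch\|u\| .
\end{equation}

Fix $i\geq1$. Choose $\chi',\chi''\in C_c^\infty(U_i)$ with $\chi'=1$ near $\supp\chi_i$ and $\chi''=1$ near $\supp\chi'$. Put
$$
T_i=\chi'(hD)\Op(\chi''[G]),\qquad\lambda_i=\chi''[\lambda].
$$
Then $T_i=\Op([\chi'\circ G])+O(h^J)$. We have the formal identities
$$
(\chi_i\circ F)\circ\chi'\circ G=\chi_i,\qquad\lambda\circ\chi'\circ G=(\chi'\circ X)\circ a .
$$
The first holds because $(\chi_i\circ F)\circ\chi'=(\chi_i\circ F)\chi'=\chi_i\circ F$, and the second because $\lambda$ commutes with $\chi'$. They imply
\begin{equation}\label{localpart}
\begin{aligned}
\|\chi_i(hD)u\|&\leq C\|T_iu\|+Ch^J\|u\|,\\
\|\lambda_i(hD)T_iu\|&\leq C\|L_hu\|+Ch^J\|u\| .
\end{aligned}
\end{equation}

Let $Z_i=\{\xi\in\supp\chi':\ |\lambda_i(\xi)|\leq h^{J-1}\}$ and $f_i=1_{Z_i}(hD)$. For small $h$ we have $\re(\gamma_i\partial_{j_i}[\lambda])\geq c/2$ on the ball $U_i$. Hence $|Z_i|\leq Ch^{J-1}$ and $\Tr f_i\leq Ch^{J-1-d}$. By Plancherel's formula,
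$$
\|T_iu\|\leq\|f_iT_iu\|+h^{1-J}\|\lambda_i(hD)T_iu\| .
$$
Combining this with \eqref{ellipticpart} and \eqref{localpart} gives \eqref{aprioriest} with an additional term $Ch\|u\|$ on the right, which is absorbed for small $h$.
\end{proof}

\section{Continuity of the density of states}\label{secdos}

We can now prove the main result.

\begin{thm}\label{main}
Let $d\in\{2,3\}$ and $1\leq s\leq\infty$, assume \eqref{arith}, and let $L$ be a reduced quasi-periodic elliptic system. For every $\kappa<1$ and $E_0>0$ there exists $C>0$ such that
$$
n_{L-E}(\ep)\leq C(\log1/\ep)^{-\kappa},\qquad0<\ep\leq1/2,\quad E\in\C,\quad|E|\leq E_0 .
$$
In particular \eqref{intro2} holds if $L$ is self-adjoint.
\end{thm}
\begin{proof}
We write $L$ for $L-E$. Fix an integer $J>d+1$, let $\tau$ be large, and consider $L(k)$ for $k=i\tau zy$, where $z\in\C$ and $|z|<3$.

\emph{Step 1: reduction to a finite algebra.} Let $\Pi=1_{\{|\eta|\leq\rho\tau\}}(D)$. Here the constant $\rho$ is so large that $\|A(\eta+k)^{-1}\|\leq C|\eta|^{-m}$ for real $\eta$ with $|\eta|\geq\rho\tau$. Let $L_{ij}$ be the blocks of $L(k)$ with respect to $\Pi$ and $\Pi^\perp=I-\Pi$. The operator $A(D+k)$ commutes with $\Pi$, and $W=L(k)-A(D+k)$ satisfies
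$$
\|W\Pi\|\leq C\tau^{m-1},\qquad\|WA(D+k)^{-1}\Pi^\perp\|\leq C\tau^{-1}.
$$
So $L_{22}$ is invertible by a Neumann series, and
\begin{equation}\label{blocks}
\|L_{22}^{-1}\|+\|L_{12}L_{22}^{-1}\|+\|L_{22}^{-1}L_{21}\|\leq C\tau^{-1}.
\end{equation}
The Schur complement $M(z)=L_{11}-L_{12}L_{22}^{-1}L_{21}$ is holomorphic with values in $\Pi\M\Pi$. We have $\|M(z)\|\leq C\tau^m$ and $\Tr\Pi\leq C\tau^d$.

\emph{Step 2: the point $z=1$.} Let $e\leq\Pi$ be the spectral projection of $|M(1)|$ for $[0,\tau^{-J}]$. For $w\in\ran e$ put $u=w-L_{22}^{-1}L_{21}w$. Then $L(i\tau y)u=M(1)w$ and $\|u\|\geq\|w\|$. With $h=1/\tau$ this gives $\|L_hu\|\leq h^{J+m}\|u\|$. By \eqref{aprioriest} the map $w\mapsto(f_iT_iu)_i$ is injective on $\ran e$, and Lemma \ref{compare} yields
\begin{equation}\label{smalltrace}
\Tr e\leq C\tau^{d+1-J}.
\end{equation}
Since $\Pi\M\Pi$ is finite, we can write $M(1)=S|M(1)|$ with $S$ unitary in this algebra. Set
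$$
\widetilde M(z)=M(z)+Se,\qquad\varphi(z)=\Tr\log\big(|\widetilde M(z)|/\beta\big),
$$
where $\beta=C\tau^m\geq4$ bounds $\|\widetilde M(z)\|$. Then $\varphi\leq0$, and $\varphi$ is subharmonic by Lemma \ref{brown}. As $|\widetilde M(1)|=|M(1)|+e\geq\tau^{-J}\Pi$, we have
\begin{equation}\label{lower}
\varphi(1)\geq-C\tau^d\log\tau .
\end{equation}

\emph{Step 3: the segment $[-i,i]$.} Here $k$ is real. By \eqref{gauge} the projection $f=1_{[0,\ep]}(|L(k)|)$ has trace $n_L(\ep)$. For $u\in\ran f$ we use the identities
$$
\Pi^\perp u=L_{22}^{-1}\big(\Pi^\perp L(k)u-L_{21}\Pi u\big),\qquad M(z)\Pi u=\big(\Pi-L_{12}L_{22}^{-1}\Pi^\perp\big)L(k)u .
$$
Together with \eqref{blocks} they give
$$
\|\Pi u\|\geq\|u\|/2,\qquad\|M(z)\Pi u\|\leq4\ep\|\Pi u\|.
$$
Let $g\leq\Pi$ be the spectral projection of $|\widetilde M(z)|$ for $[0,4\ep]$. If $e\Pi u=0$ then $\widetilde M(z)\Pi u=M(z)\Pi u$. If also $g\Pi u=0$, the last two inequalities force $u=0$. By Lemma \ref{compare}, $\Tr g\geq n_L(\ep)-\Tr e$. Hence
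\begin{equation}\label{upper}
\varphi(z)\leq-\big(n_L(\ep)-\Tr e\big)_+\log(1/\ep),\qquad z\in[-i,i].
\end{equation}

\emph{Step 4: conclusion.} Let $c_0>0$ be the harmonic measure of $[-i,i]$ at the point $1$ in the domain $\{|z|<2\}\setminus[-i,i]$. By the maximum principle, $\varphi(1)$ is at most $c_0$ times the right hand side of \eqref{upper}. With \eqref{smalltrace} and \eqref{lower} we get
$$
n_L(\ep)\leq C\tau^{d+1-J}+\frac{C\tau^d\log\tau}{\log(1/\ep)}
$$
for all $\tau\geq\tau_0$ and $0<\ep\leq1/2$. The choice $\tau=\max(\tau_0,(\log1/\ep)^{1/J})$ gives the theorem with $\kappa=1-(d+1)/J$, and $J$ is arbitrary.
\end{proof}

\begin{cor}\label{periodic}
Let $d\in\{2,3\}$ and let $L$ be a reduced elliptic system of the form \eqref{intro1} with smooth periodic coefficients. Then $L$ has no eigenvalue in $L^2(\R^d;\C^N)$. If $L$ is self-adjoint, its spectrum is purely absolutely continuous.
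\end{cor}
\begin{proof}
By Theorem \ref{main} the projection on the kernel of $L-E$ in $\mathscr H$ has trace zero, so it vanishes. In the periodic case all the $L_\theta$ are translates of one another. Thus each $L_\theta-E$ is injective.
\end{proof}

Together with Example \ref{ex1} this settles the scalar problem in the plane.

\begin{cor}
A homogeneous elliptic polynomial in two variables is the principal symbol of a scalar operator with smooth periodic coefficients and an $L^2$ eigenvalue if and only if it has a repeated factor.
\end{cor}

\section{Gevrey potentials in arbitrary dimension}\label{secgevrey}

In this section $d$ is arbitrary, and $Q$ is a complex polynomial of degree $m\geq2$ whose principal part satisfies
\begin{equation}\label{nonsing}
Q_m(\xi)>0,\quad\xi\in\R^d\setminus0,\qquad\nabla Q_m(\zeta)\neq0,\quad\zeta\in\C^d\setminus0 .
\end{equation}
The second condition says that the discriminant of $Q_m$ does not vanish.

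\begin{thm}\label{alldim}
Assume \eqref{nonsing} and let $V$ be a periodic $N\times N$ matrix function of class $G^s$, $1\leq s<\infty$. Then $Q(D)+V$ has no eigenvalue in $L^2(\R^d;\C^N)$. If $Q$ is real and $V$ is Hermitian, the spectrum is purely absolutely continuous.
\end{thm}

After a linear change of variables $V$ is $2\pi\Z^d$-periodic. There are $\gamma>0$ and $b\geq1$ such that its Fourier coefficients satisfy
\begin{equation}\label{Vdecay}
\sum_{n\in\Z^d}|V_n|\exp(\gamma|n|^{1/s})\leq b .
\end{equation}
For $\zeta\in\C^d$ the operator $Q(D+\zeta)+V$ on the torus acts on Fourier coefficients by
$$
(H(\zeta)u)(v)=Q(\zeta+v)u(v)+\sum_{v'\in\Z^d}V_{v-v'}u(v'),\qquad v\in\Z^d .
$$
Let $H_B(\zeta)$ be the finite matrix obtained by restricting to $|v|,|v'|\leq B$.

The proof needs two lemmas. The first shows that, at one of a bounded number of scales, the lattice points where $Q$ is small form an isolated cluster.

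\begin{lem}\label{separation}
There exist $j_0$, $c>0$ and $C_0\geq1$, depending only on $Q_m$, with the following property. Let $2\leq B_0\leq B_1\leq\cdots$, let $\zeta\in\C^d$, and set
$$
S_j(\zeta)=\{v\in\Z^d:\ |v|\leq B_j,\ |Q(\zeta+v)|\leq B_j\}.
$$
Then for some $j\leq j_0$ we have
\begin{equation}\label{sep}
\re Q(\zeta+v)\geq c|v|^m-B_j^{C_0},\qquad v\in S_{j+1}(\zeta).
\end{equation}
\end{lem}
\begin{proof}
Write $Q(\zeta+v)=Q_m(v)+q(v)$, where $\deg q<m$. Let $j_0$ be the number of multi-indices with $|\alpha|<m$, and let $\iota(v)=(v^\alpha)_{|\alpha|<m}\in\Z^{j_0}$. The linear spans of the sets $\iota(S_j)$ increase with $j$. So for some $j\leq j_0$ the spans of $\iota(S_j)$ and $\iota(S_{j+1})$ coincide. If they are zero, then $S_{j+1}$ is empty and there is nothing to prove.

Otherwise choose $v_1,\dots,v_r\in S_j$ such that the $\iota(v_i)$ form a basis of the span. Then $|q(v_i)|\leq CB_j^m$. The matrix with rows $\iota(v_i)$ has entries bounded by $B_j^m$, and one of its $r\times r$ minors is a nonzero integer. By Cramer's rule there is a polynomial $q'$ of degree less than $m$, with coefficients bounded by $B_j^C$, such that $q'(v_i)=q(v_i)$ for all $i$. By linearity $q'=q$ on $S_{j+1}$. On this set we thus have
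$$
\re Q(\zeta+v)\geq Q_m(v)-CB_j^C(1+|v|)^{m-1},
$$
and \eqref{sep} follows from Young's inequality.
\end{proof}

Let $\tau$ be large and fix the scales
$$
B_0=(\log\tau)^2,\qquad B_{j+1}=B_j^{s(dC_0+3)} .
$$
Each of $B_0,\dots,B_{j_0+1}$ is a fixed power of $\log\tau$. By ellipticity there is a constant $C_*$ such that $|\operatorname{Im}\zeta|\leq2\tau$ and $|Q(\zeta)|\leq b$ imply $|\zeta|\leq C_*\tau$. Put
$$
Y=\{\zeta\in\C^d:\ \tau/2\leq|\zeta|\leq C_*\tau\},
$$
and let $Y_j$ be the set of $\zeta\in Y$ for which \eqref{sep} holds. Then $Y=\bigcup_{j\leq j_0}Y_j$.

\begin{lem}\label{cartan}
There is a set $\mathscr E\subseteq\C^d$, whose measure tends to zero as $\tau\to\infty$, such that
$$
\|H_{B_{j+1}/2}(\zeta)^{-1}\|\leq\exp\big(B_j^{dC_0+2}\big),\qquad\zeta\in Y_j\setminus\mathscr E,\quad j\leq j_0 .
$$
\end{lem}
\begin{proof}
Fix $j$ and $\zeta_0\in Y_j$, and write $T=B_j^{C_0}$ and $B=B_{j+1}/2$. Note that $T=o(B)$. By \eqref{nonsing} the vector $g=\nabla Q(\zeta_0)$ satisfies $|g|\geq c\tau^{m-1}$. So the point
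$$
\zeta_1=\zeta_0+3T\overline g/|g|^2
$$
lies within $r=\rho T\tau^{1-m}$ of $\zeta_0$, for a suitable constant $\rho$. For large $\tau$ we have $r\leq1$. For $|v|\leq B$ and $|\zeta-\zeta_0|\leq5r$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{aligned}
|Q(\zeta+v)-Q(\zeta_0+v)|&\leq C_1T,\\
Q(\zeta_1+v)-Q(\zeta_0+v)&=3T+O(TB/\tau).
\end{aligned}
\end{equation}
Let
$$
\Lambda=\{v\in\Z^d:\ |v|\leq B,\ |Q(\zeta_0+v)|\leq(C_1+1)T\}.
$$
Then $\Lambda\subseteq S_{j+1}(\zeta_0)$, and \eqref{sep} shows that $\#\Lambda\leq CT^d$.

Outside $\Lambda$ we have $|Q(\zeta+v)|\geq T\geq b+1$ for all $|\zeta-\zeta_0|\leq5r$. So the block of $H_B(\zeta)$ on the complement of $\Lambda$ has an inverse of norm at most one. If $\Lambda$ is empty this is the desired bound. Otherwise the Schur complement $M(\zeta)$ on $\Lambda$ is a holomorphic matrix of size $N\#\Lambda$, and
\begin{equation}\label{schur}
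\|M(\zeta)\|\leq CT,\qquad\|H_B(\zeta)^{-1}\|\leq C\big(1+\|M(\zeta)^{-1}\|\big).
\end{equation}

At $\zeta_1$ all the values $Q(\zeta_1+v)$, $|v|\leq B$, have modulus at least $T$. For $v\in S_{j+1}(\zeta_0)$ this is because their real parts are at least $T$, by \eqref{sep} and \eqref{taylor}. For the other $v$ it follows from $|Q(\zeta_0+v)|>B_{j+1}$. Hence $\|H_B(\zeta_1)^{-1}\|\leq1$. Since $M(\zeta_1)^{-1}$ is a block of this inverse, $|\det M(\zeta_1)|\geq1$.

We now use \cite[Theorem 4.4.5]{Hormander}: if $\psi$ is plurisubharmonic in the unit ball of $\C^d$, $\psi<1$ and $\psi(0)=0$, then $\int_{|z|<1/2}e^{-\psi}\leq C_d$. Let $K=1+N\#\Lambda\log(CT)$ and apply this to
$$
\psi=K^{-1}\log\big|\det M/\det M(\zeta_1)\big|
$$
on the ball $|\zeta-\zeta_1|<4r$. It follows that $|\det M(\zeta)|\geq e^{-KB_j}$ on the ball $|\zeta-\zeta_0|<r$, outside a subset of relative measure at most $Ce^{-B_j}$. Where this bound holds, $\|M(\zeta)^{-1}\|\leq e^{K(B_j+1)}$. As $K\leq CB_j^{dC_0}\log B_j$, the estimate of the lemma follows there from \eqref{schur}.

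Finally, the balls of radius $r$ centered at a maximal $r$-separated subset of $Y_j$ cover $Y_j$, and their total volume is at most $C\tau^{2d}$. The union $\mathscr E$ of all the exceptional subsets, for $j\leq j_0$, has measure at most $C\tau^{2d}e^{-B_0}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldim}]
The eigenvalue can be absorbed in $V$, so we consider the kernel. It suffices to find one $k\in\C^d$ for which $H(k)$ is injective. Indeed, $Q(D+k)+V$ is an entire family of Fredholm operators of index zero from $H^m(\T^d)$ to $L^2(\T^d)$. If it is invertible at one point, it is invertible for almost every real $k$. The Floquet transform of an $L^2$ solution then vanishes.

For large $\tau$ we can choose $k$ with $|k-(i\tau,0,\dots,0)|<1$ such that $k+\Z^d$ does not meet $\mathscr E$. This is because the excluded $k$ have measure at most $C|\mathscr E|$. Suppose $H(k)$ has a nonzero null vector in $\ell^2$, and let its modulus be largest at $n_0$. Put $\zeta=k+n_0$. After translation and normalization we have
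$$
H(\zeta)u=0,\qquad|u(v)|\leq|u(0)|=1 .
$$
The equation at $v=0$ gives $|Q(\zeta)|\leq b$. So $\zeta\in Y_j\setminus\mathscr E$ for some $j\leq j_0$. Let $B=B_{j+1}/2$.

Let $S=\{v\in\Z^d:\ |Q(\zeta+v)|\leq2b\}$ and
$$
w(v)=\exp\big(\gamma\min(\operatorname{dist}(v,S),B)^{1/s}\big).
$$
Then $w(v)\leq w(v')\exp(\gamma|v-v'|^{1/s})$. For $v\notin S$ the equation and \eqref{Vdecay} give $w(v)|u(v)|\leq\frac12\sup w|u|$, while $w|u|\leq1$ on $S$. The supremum is finite, and therefore $w|u|\leq1$ everywhere.

By \eqref{sep}, the points of $S$ with $|v|\leq2B$ satisfy $|v|\leq CB_j^{C_0}\leq B/2$. Hence
$$
|u(v')|\leq\exp\big(-\gamma(B/2)^{1/s}\big),\qquad B<|v'|\leq3B/2 .
$$
Let $u_B$ be the restriction of $u$ to $|v|\leq B$. We have
$$
(H_B(\zeta)u_B)(v)=-\sum_{|v'|>B}V_{v-v'}u(v'),\qquad|v|\leq B .
$$
In each term either $|v'|\leq3B/2$ or $|v-v'|\geq B/2$. By \eqref{Vdecay} the sum is at most $b\exp(-\gamma(B/2)^{1/s})$ in modulus. Lemma \ref{cartan} now gives
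$$
1\leq\|u_B\|\leq CB^{d/2}\exp\big(B_j^{dC_0+2}-\gamma4^{-1/s}B_j^{dC_0+3}\big),
$$
which is false for large $\tau$.
\end{proof}

\section{Applications to anisotropic media}\label{secappl}

We return to $d=3$. Let $\epsilon_0,\mu_0$ be real symmetric positive definite $3\times3$ matrices, and let $a,b$ be smooth positive functions, periodic with respect to the same lattice. Put $\epsilon=a\epsilon_0$ and $\mu=b\mu_0$. The Maxwell operator
$$
(\mathbf E,\mathbf H)\mapsto\big(i\epsilon^{-1}\curl\mathbf H,\,-i\mu^{-1}\curl\mathbf E\big)
$$
is self-adjoint on the fields with $\dv\epsilon\mathbf E=\dv\mu\mathbf H=0$, in $L^2$ with the weights $\epsilon$ and $\mu$. The medium is birefringent when $\epsilon_0$ and $\mu_0$ are not proportional.

\begin{thm}
If $\epsilon_0$ and $\mu_0$ are not proportional, the Maxwell operator has purely absolutely continuous spectrum.
\end{thm}
\begin{proof}
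Choose real symmetric positive definite matrices $M_1,M_2$ such that no two of $\epsilon_0,\mu_0,M_1,M_2$ are proportional. An eigenfunction with eigenvalue $\lambda$ gives a solution, with $\phi=\psi=0$, of the $8\times8$ system
\begin{align*}
\curl\mathbf E+M_1\nabla\phi-i\lambda\mu\mathbf H&=0,&a^{-1}\dv(a\epsilon_0\mathbf E)&=0,\\
\curl\mathbf H+M_2\nabla\psi+i\lambda\epsilon\mathbf E&=0,&b^{-1}\dv(b\mu_0\mathbf H)&=0 .
\end{align*}
Its principal symbol is constant and block diagonal. The adjugate of the matrix $\zeta\times{}$ is $\zeta\zeta^t$, so
$$
\det\begin{pmatrix}\zeta\times{}&M_1\zeta\\(\epsilon_0\zeta)^t&0\end{pmatrix}=-(\zeta\cdot\epsilon_0\zeta)(\zeta\cdot M_1\zeta),
$$
and likewise for the second block. Positive definite quadratic forms in three variables are irreducible. The system is therefore elliptic and reduced, and Corollary \ref{periodic} excludes eigenvalues.

There is no singular continuous spectrum either. Indeed, the square of the Maxwell operator is the restriction, to a reducing subspace, of the direct sum of the self-adjoint elliptic operators
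$$
\epsilon^{-1}\curl\mu^{-1}\curl{}-\nabla\dv\epsilon\qquad\mbox{and}\qquad\mu^{-1}\curl\epsilon^{-1}\curl{}-\nabla\dv\mu .\qedhere
$$
\end{proof}

Next let $\mathbf C=(C_{ijkl})$ be a constant stiffness tensor, with the usual symmetries and positive definite on symmetric matrices. Its Christoffel matrix is $\Gamma(\xi)_{ik}=\sum_{j,l}C_{ijkl}\xi_j\xi_l$.

\begin{thm}
Suppose $\det\Gamma$ has no repeated factor; this holds for all $\mathbf C$ outside a proper algebraic subset. Then for all $a,b$ as above, the operator $u\mapsto-b^{-1}\dv(a\mathbf C\nabla u)$ in $L^2(\R^3,b\,dx;\C^3)$ has purely absolutely continuous spectrum.
\end{thm}
\begin{proof}
After multiplication by $b/a$, the eigenvalue equation has the form \eqref{intro1} with $A=\Gamma$, and Corollary \ref{periodic} applies. The sextics with a repeated factor form an algebraic set, so it remains to exhibit one tensor whose determinant lies outside it. The cubic tensor with Voigt constants $c_{11}=3$, $c_{12}=-1$, $c_{44}=1$ is positive definite and has $\det\Gamma=\prod_{j=1}^3(|\xi|^2+2\xi_j^2)$.
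\end{proof}

We end by relating these results to earlier ones. When $\epsilon_0$ and $\mu_0$ are proportional, a linear change of variables leads to the isotropic case of \cite{Morame}. For $A(\xi)=|\xi|^2$, Corollary \ref{periodic} gives back the theorems of \cite{BS,Sobolev} for smooth potentials and $d\leq3$. Those papers need less smoothness, and \cite{Sobolev} covers every $d$. The bounds of \cite{BK} allow any bounded potential, whereas Theorem \ref{main} requires quasi-periodicity but admits all lower order terms, all orders, and systems. In \cite{KL} the obstacle to a general theory was identified as a holomorphic vector bundle over a two-dimensional torus. For a reduced system the corresponding transport equation is scalar, which is why Lemma \ref{transport} suffices. The $4\times4$ Dirac operator and the isotropic Lam\'e operator are not reduced, and our results do not apply to them. We also leave open whether Theorem \ref{alldim} holds for $V\in C^\infty$, or without the second condition in \eqref{nonsing}.

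\end{document}
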